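\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[theorem]
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\begin{document}

\title{Non-radiating vacuum black holes need not be stationary}
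\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, asymptotically flat vacuum black holes which neither emit nor receive radiation at null infinity, and which have no Killing field in their domain of outer communications. They can be taken arbitrarily close to any subextremal Kerr solution, and equal to it outside an arbitrarily small neighborhood of the bifurcation sphere. Thus the known stationarity of non-radiating space-times near infinity does not propagate to the interior. We also construct time-periodic, non-stationary vacuum ends which are exactly Schwarzschild outside any given cylinder inside the photon sphere. The proof rests on a Carleman estimate for the linearized Einstein equations in which integrals against null dusts make up for a lack of convexity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

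We construct smooth solutions of the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric(g)=0
\end{equation}
in $3+1$ dimensions which answer the following question in the negative.

\begin{question}
Suppose an asymptotically flat vacuum space-time carries no radiation through $\mc I^+$ or $\mc I^-$. Must its domain of outer communications be stationary?
\end{question}

This question motivated the uniqueness theorems from infinity of Alexakis, Schlue and Shao \cite{ASS}. It is part of the usual picture of long-time dynamics: radiation escapes, what does not radiate is stationary, and a stationary black hole is Kerr. Smooth versions of the last step were recently proved by Radu \cite{Radu} and by Huang, Li, Li and Zhu \cite{HLLZ}. We show that the middle step is false if radiation is measured at infinity alone, even when the metric is \emph{exactly} Kerr near all of infinity.

\subsection{Non-radiating and time-periodic space-times}

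The problem goes back to Papapetrou \cite{Pap}. Bi\v c\'ak, Scholtz and Tod \cite{BST} proved that time-periodic vacuum space-times which are analytic up to null infinity are stationary near infinity. Alexakis and Schlue \cite{AS} removed the analyticity by means of the Carleman estimates of \cite{ASS}. They reached the same conclusion for non-radiating space-times with suitable expansions at infinity. These theorems produce a Killing field only near infinity, and \cite{AS} identifies trapped null geodesics as the obstacle to extending it further. Our examples show that it need not extend.

It matters that both null infinities are involved. Dynamical black holes with prescribed data on $\mc I^+$ and the future horizon were constructed by Dafermos, Holzegel and Rodnianski \cite{DHR}, by solving backwards in time. Prescribing the metric near $\mc I^-$ as well is an overdetermined problem.

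\subsection{Unique continuation and pseudoconvexity}

Solutions of linear wave equations continue uniquely across a strongly pseudo-convex hypersurface \cite{Hor}. For a timelike hypersurface this condition says that tangent null geodesics bend into the side where the solution is known. Under the same condition, vacuum metrics and their Killing fields continue uniquely, by work of Alexakis \cite{Ale} and of Ionescu and Klainerman \cite{IK}.

Without pseudo-convexity, Alinhac \cite{Ali} and Alinhac and Baouendi \cite{AB} constructed linear counterexamples. They first build a solution and then define a potential for which it solves the equation. No such freedom exists for \eqref{eve}. M\'etivier \cite{Met} showed that Holmgren's theorem fails for certain nonlinear analytic systems, which are not wave equations; see \cite{LL} for a discussion. The closest result for \eqref{eve} is that of \cite{IK}, where Killing fields are shown not to extend across certain \emph{null} hypersurfaces. Those examples are local, and come from a well-posed characteristic problem. We have to leave the background across a \emph{timelike} hypersurface, along a whole sphere at once, and the corresponding Cauchy problem is ill-posed.

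\section{Results and Discussion}\label{sec:results}

\subsection{Non-radiating black holes}

Let $(\mc K,g_K)$ be the globally hyperbolic Kruskal extension of a subextremal Kerr exterior $\mc E$. The Schwarzschild case is included. Let $S$ be the bifurcation sphere, and let $\mc E_\infty=\{r>R_0\}\subset\mc E$ be the asymptotic region.

\begin{theorem}\label{thm1}
Let $\mc N$ be a relatively compact neighborhood of $S$, and let $n\in\mathbb N$ and $\gamma>0$. There exist an open set $\mc M\subset\mc K$ containing the closure of $\mc E$, and a smooth vacuum metric $g$ on $\mc M$, such that:
\begin{enumerate}
\item $g=g_K$ on $\mc M\setminus\mc N$, and $\|g-g_K\|_{C^n}<\gamma$.
\item $(\mc M,g)$ is globally hyperbolic. Its domain of outer communications $\mc E_g=I^+(\mc E_\infty)\cap I^-(\mc E_\infty)$ has its closure in $\mc K$ contained in $\mc M$.
\item $g$ has no non-zero Killing field on $\mc E_g$.
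\end{enumerate}
\end{theorem}

\begin{rmk}
By (1), the news vanishes and the Bondi mass is constant on all of $\mc I^+$ and $\mc I^-$. No assumption of regularity or decay at infinity can exclude these examples. By (2), the metric is smooth across both event horizons, and the boundary of $\mc M$ is hidden behind them.
\end{rmk}

\begin{rmk}
The effect is nonlinear. By Holmgren's theorem, a solution of $\Box_{g_K}\phi=0$ on $\mc E$ which vanishes on $\mc E_\infty$ vanishes identically. In our examples, gravitational waves leave the white hole, turn around, and fall into the black hole. The tail that each wave would send to infinity is cancelled exactly by the self-interaction of weaker waves of higher frequency.
\end{rmk}

\subsection{Time-periodic ends}

\begin{theorem}\label{thm2}
Let $g_S$ be the Schwarzschild metric of mass $M>0$. Fix $r_0\in(2M,3M)$ and a period $t_0>0$. There is $r_1\in(2M,r_0)$ such that $\R\times\{r>r_1\}\times\Sph^2$ carries smooth vacuum metrics, arbitrarily close to $g_S$ in any $C^n$ norm, which are $t_0$-periodic in time, equal $g_S$ for $r\ge r_0$, and have no non-zero Killing field.
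\end{theorem}

\begin{rmk}
The threshold $3M$ is the natural one. The cylinders $\{r=r_0\}$ with $r_0>3M$ are strongly pseudo-convex from the outside, so Killing fields extend across them by \cite[Theorem 1.2]{IK}.
\end{rmk}

\begin{rmk}
The space-times of Theorem \ref{thm2} have an inner boundary. We do not decide whether \emph{complete} time-periodic vacuum space-times must be stationary. Likewise, Theorem \ref{thm1} does not address black holes for which the fluxes through the horizons also vanish.
\end{rmk}

\subsection{Concave hypersurfaces}

Both theorems follow from one construction. Let $(\mc U,g_0)$ be a smooth connected vacuum space-time with a global orthonormal frame. We assume that $\mc U$ is an open subset of a flat $4$-torus, whose coordinates $z$ are used to define norms and Fourier multipliers. Let $x,t$ be smooth functions such that:
\begin{itemize}
\item[(C1)] $g_0(\nabla x,\nabla x)=1$ and $g_0(\nabla x,\nabla t)=0$.
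\item[(C2)] $\{|x|+|t|\le c\}$ is compact for small $c>0$, and $\{x=t=0\}$ is non-empty.
\item[(C3)] On $\{x=t=0\}$, we have $\nabla^2x(v,v)>0$ for all null $v\neq0$ with $v(x)=0$.
\end{itemize}
The choice $t\equiv0$ is allowed. Given $\delta>0$, set
\[
\varrho=x+t^2,\qquad \Omega_b=\{x>-3\delta,\ \varrho<b\}.
\]

\begin{theorem}\label{thm3}
There exist $\delta>0$ and a compact set $\mc U_0\subset\mc U$ with the following property. Let $|a|<\delta$. Let $\mc V\subset\Omega_\delta$ be a connected open set which meets $\{x>a\}$ and contains a point $z_*$ with $x(z_*)<a$. Then there are smooth metrics $g$ on $\mc U$, arbitrarily close to $g_0$ in any $C^n$ norm, such that:
\begin{enumerate}
\item $\Ric(g)=0$ in $\Omega_\delta$, and $g-g_0$ is supported in $\mc U_0\cap\{x\ge a\}$.
\item If a Killing field of $(\mc V,g)$ agrees near $z_*$ with a Killing field $Z_0$ of $(\mc U,g_0)$, then $Z_0=0$.
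\end{enumerate}
\end{theorem}

\subsection{Discussion of the Ideas}

We correct an approximate solution infinitely many times, moving the edge of its support slightly outwards at each step.

\begin{itemize}
\item \emph{A concave weight.} To solve the linearized equations with support in $\{x\ge a\}$, one needs an estimate for the adjoint problem. It runs from large to small $x$, which by (C3) is the pseudo-convex direction. We obtain it from a wave equation for the curvature coupled to transport equations, as in \cite{Ale,IK}. To keep the corrections small, the Carleman weight must be very steep near $\{x=a\}$ and nearly flat elsewhere. The estimate then fails at frequencies comparable to the slope of the weight.

\item \emph{Null dust as a control.} The modes responsible for the failure have spacelike tangential frequency and two polarizations. There are exactly two null directions tangent to the level sets of $x$ and annihilated by such a frequency. Integration along them detects both polarizations. By duality, the linearized equations can be solved after adding beams of null dust that stay near $\{x\ge a\}$. That light rays detect spacelike frequencies is well known \cite{LOSU}. The localization of a ray transform by an exponential weight follows an idea of Uhlmann and Vasy \cite{UV}.

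\item \emph{Positivity.} Only dust of positive density is available. This costs nothing, because a beam whose density does not oscillate can be absorbed by an elliptic expansion.

\item \emph{Dust from gravitational waves.} High-frequency vacuum waves act as null dust on average \cite{Isa,CB,Bur}; see \cite{HL,LR,Tou} for rigorous constructions. We use them to cancel an error at the price of a smaller one of higher frequency, in the manner of Nash \cite{Nash}. Our frequencies grow much more slowly than our amplitudes decay. Hence only quadratic interactions matter, and the limit is smooth.
\end{itemize}

\subsection{Outline of the Paper}

In Section \ref{sec:model} we deduce Theorems \ref{thm1} and \ref{thm2} from Theorem \ref{thm3}. Section \ref{sec:carleman} contains the Carleman estimate, and Section \ref{sec:proof} the proof of Theorem \ref{thm3}.

\section{The Model Space-times}\label{sec:model}

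\subsection{Concavity near the Kerr bifurcation sphere}

We use the Kruskal coordinates of \cite[Ch.~3]{ON}. The manifold $\mc K$ is the product of $\Sph^2$ with a domain in the $(U,V)$-plane. It is simply connected, and $g_K$ is analytic. We have $\mc E=\{U<0<V\}$ and $S=\{U=V=0\}$. The level sets of $UV$ in $\{UV>0\}$ are the spacelike hypersurfaces of constant $r$. The hypersurfaces $\{U=0\}$ and $\{V=0\}$ are null, and $g_K(\ud U,\ud V)<0$ on them. The maps $(U,V)\mapsto(e^{-s}U,e^sV)$ are isometries. It follows that, on compact sets,
\begin{equation}\label{kerr}
g_K(\ud U,\ud U)=O(U^2),\qquad g_K(\ud V,\ud V)=O(V^2).
\end{equation}

Put $\bar t=(V+U)/2$ and $\bar x=(V-U)/2$. Near $S$, the gradient of $\bar t$ is timelike and that of $\bar x$ is spacelike. For null $v\ne0$ at $S$ we have $v(\bar t)\neq0$. So, for a large constant $K$,
\[
\nabla^2(K\bar t^{\,2}-\bar x)(v,v)=2K\,v(\bar t)^2-\nabla^2\bar x(v,v)>0.
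\]
Let $x$ be the signed distance from $\Gamma=\{\bar x=K\bar t^{\,2}\}$, positive where $\bar x<K\bar t^{\,2}$. Let $t$ equal $\bar t$ on $\Gamma$ and be constant along the normal geodesics. Then (C1)--(C3) hold on a small neighborhood $\mc U$ of $S$, on which we may assume $|\bar t|\le1/(2K)$. This neighborhood is a product of an interval with a spherical shell in $\R^3$. It embeds in a torus and has an orthonormal frame.

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a smooth function $f$ on $\R$ with $0<f<2$, $f'<0$, and $f(V)=1/V$ for $V\ge1$. Set
\[
\mc M_\epsilon=\{U<\epsilon f(V),\ V>-\epsilon f(-U)\}.
\]
For small $\epsilon$, the hypersurface $\{U=\epsilon f(V),\,V\ge-1\}$ is spacelike. For $V\ge1$ it is a level set of $UV$. For $|V|\le1$, by \eqref{kerr}, its conormal has squared norm $-2\epsilon f'g_K(\ud U,\ud V)+O(\epsilon^2)<0$. The same holds for the past boundary of $\mc M_\epsilon$.

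Take $\mc M=\mc M_\epsilon$ and $a=-\epsilon$. On $\mc M\cap\mc U\cap\{x\ge a\}$ we have
\[
|\bar t|-2\epsilon<\bar x\le K\bar t^{\,2}+C\epsilon,
\]
and hence $|\bar t|+|\bar x|\le C\epsilon$. For small $\epsilon$ this set lies in $\mc N\cap\Omega_\delta$. Choose $\mc V$ with compact closure in $\mc E\cap\Omega_\delta$, crossing $\{x=a\}$. Apply Theorem \ref{thm3}, and extend $g$ by $g_K$ to $\mc K$. Then $g$ is vacuum on $\mc M$, and (1) holds.

If $g$ is close enough to $g_K$, the future and past boundaries of $\mc M_{\epsilon'}$ remain spacelike for $\epsilon/2\le\epsilon'\le\epsilon$. A causal curve in $\mc M$ with endpoints in $\mc M_{\epsilon'}$ therefore stays in $\mc M_{\epsilon'}$. In particular $\mc E_g\subset\mc M_{\epsilon/2}$. Global hyperbolicity is stable under small perturbations with fixed compact support \cite{BM}, so $(\mc K,g)$ is globally hyperbolic. Thus $(\mc M,g)$ is strongly causal with relatively compact causal diamonds, and so is globally hyperbolic \cite[Ch.~4]{BEE}. This proves (2).

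By compactness, $\mc V\subset\mc E_g$ when $g$ is close to $g_K$. Let $Z$ be a Killing field of $g$ on $\mc E_g$. Near $z_*$ it is a Killing field of $g_K$. Local Killing fields of a simply connected analytic space-time extend globally \cite{Nom}, so $Z$ vanishes near $z_*$ by Theorem \ref{thm3}(2). Since $\mc E_g$ is connected, $Z=0$.
\end{proof}

\subsection{Concavity inside the photon sphere}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mc U=(\R/t_0\mathbb Z)\times\{|r-r_0|<c\}\times\Sph^2$ with $c$ small, and put
\[
x=\int_r^{r_0}(1-2M/s)^{-1/2}\,\ud s,\qquad t\equiv0.
\]
A null geodesic with angular momentum $j$ satisfies $\ddot r=j^2(r-3M)/r^4$. If it is tangent to $\{r=r_0\}$, then $j\ne0$, and so $\ddot x>0$ at the point of tangency. Hence (C1)--(C3) hold. Apply Theorem \ref{thm3} with $a=0$ and $\mc V$ a small ball. Define $r_1$ by $x(r_1)=\delta$, extend $g$ by $g_S$, and pass to the universal cover. The local Killing fields of $g_S$ are spanned by the time translation and the rotations, all of which are defined on $\mc U$. So a Killing field of $g$ vanishes near $z_*$, and hence everywhere.
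\end{proof}

\section{Carleman Estimates}\label{sec:carleman}

From now on we work in the setting of Theorem \ref{thm3}.

\subsubsection*{Tubes}

By compactness, (C3) holds near $\{x=t=0\}$. Let $z\in\Omega_{2\delta}$, and let $v$ be a future null vector at $z$ of coordinate length one, with $v(x)=0$. Prescribing linear data on a spacelike hyperplane through $z$, we find an optical function $u$ with $\nabla u(z)=v$. It depends smoothly on $(z,v)$ and is defined on a ball whose radius is independent of $\delta$. If the ball and $\delta$ are small, then $x$ and $\varrho$ are uniformly convex along the integral curves of $\ell=\nabla u$. On the curve through $z$, the function $x$ reaches $4\delta$ after a parameter $O(\sqrt\delta)$ in both directions. We fix such a $\delta$.

A thin \emph{tube} around this geodesic segment then has coordinates $(s,y)\in\R\times\R^3$, smooth in $(z,v)$, such that
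\begin{equation}\label{tube}
z=(0,0),\qquad \ell=\partial_s,\qquad x(s,y)-x(0,y)=s^2q(s,y),
\end{equation}
with $q\ge c>0$ smooth. We have $x>3\delta$ near both ends of the tube, and each generator meets $\{\varrho<b\}$ in an interval. We let $\mc U_0=\{|x|\le5\delta,\ |t|\le C\sqrt\delta\}$, with $C$ so large that $\Omega_{2\delta}$ and all the tubes lie in a compact subset of its interior.

\subsubsection*{Approximate solutions}

Fix an even $\psi\in C_c^\infty(\R^4)$ with $0\le\psi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For large $\lambda$, put
\[
L=\log\log\lambda,\qquad d=L^{-2},\qquad \tau=L^{-1}\log\lambda,\qquad h=\tau^{-1}.
\]

\begin{definition}
Let $-2\delta<a<\delta<b\le2\delta$. A smooth metric $g$ is \emph{$(\lambda,\kappa,a,b)$-approximate} if $g-g_0$ is supported in $\mc U_0\cap\{x\ge a\}$ and
\begin{equation}\label{approx}
\|g-g_0\|_{C^n}\le\gamma_0A_n\lambda^{(n-n_0)_+}\ \text{ for all }n,\qquad \|\Ric(g)\|_{H^{-3}(\Omega_b)}\le\lambda^{-\kappa}.
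\end{equation}
\end{definition}

Here $H^{-3}(\Omega_b)$ is the dual of $C_c^\infty(\Omega_b)$ with the $H^3$ norm. The constants $A_n$ are fixed in \eqref{incr} below and depend only on $\psi$, $x$ and $\mc U_0$. The number $n_0$ is a large absolute constant, and $\gamma_0$ is small. We assume that $\kappa$ exceeds a large absolute constant, and that $\lambda$ is large depending on $\kappa$.

Implicit constants are independent of $g,\lambda,a,b$. They may depend on $\kappa$ and on the number of derivatives involved. Besides $\lesssim$, we write
\[
A\lap B\ \text{ if }A\lesssim L^CB\text{ for some }C,\qquad A\prec B\ \text{ if }A\lesssim\lambda^\gamma B\text{ for all }\gamma>0.
\]
Note that $L^C\lesssim\tau^\gamma$ for every $\gamma>0$, that $e^{C\tau}\prec1$, and that $e^{-c\tau/d}=O(\lambda^{-\infty})$. All cutoffs in $z$ vary on scales $\gtrsim d$ unless stated otherwise. Splitting at frequency $\lambda^{1+\gamma}$ and using both bounds in \eqref{approx}, we find for every cutoff $\chi\in C_c^\infty(\Omega_b)$ that
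\begin{equation}\label{ric}
\|\chi\Ric(g)\|_{C^n}\prec\lambda^{n+6-\kappa}\quad\text{for all }n.
\end{equation}

Fix such a $g$. We keep $\varrho$ and $\Omega_b$, but replace $x$ by $-3\delta$ plus the signed $g$-distance from $\{x=-3\delta\}$. This does not change the sets $\{x\ge a'\}$ with $a'\le a$. Then $N=\nabla x$ is a unit geodesic field with $N(\varrho)>0$. If $\gamma_0$ is small, (C3) and the construction of tubes persist for $g$. All covariant operations now refer to $g$. A symmetric tensor $k$ is \emph{tangential} if $k(N,\cdot)=0$, and $k^\top$ denotes the tangential part.

The function $x$, the tubes and the frames used below arise from $g$ by differentiating, solving ordinary differential equations, and applying the implicit function theorem. By the standard tame estimates \cite[Part II]{Ham}, their $C^n$ norms are $\lesssim\lambda^{(n-n_0+C)_+}$ with $C$ absolute. Each expansion and each use of the pseudodifferential calculus below involves a bounded number of derivatives, independent of $\kappa$. We take $n_0$ so large that these derivatives are uniformly bounded. We call a function \emph{slow} if
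\[
\|f\|_{C^n}\prec\lambda^{(n-30)_+}\quad\text{for all }n.
\]
All coefficients, cutoffs and amplitudes in this section are slow.

\subsubsection*{The linearized equations and null dusts}

Let $Ik=k-\frac12g\tr k$. The linearization of the Ricci tensor is
\begin{equation}\label{linric}
\mc Rk=-\tfrac12\mc Wk+\tfrac12\mc L_Vg,\qquad V=\dv Ik,
\end{equation}
where $\mc W$ is $\Box$ plus curvature terms of order zero. For every metric, $P=I\mc R$ is formally self-adjoint for the pairing $\la F,k\ra=\int F^{\mu\nu}k_{\mu\nu}\,\ud\mathrm{vol}_g$. Linearizing the Bianchi identity gives
\begin{equation}\label{bianchi}
\dv Pk=\Ric*\nabla k+\nabla\Ric*k.
\end{equation}

On a tube, let $\mc T=2\nabla_\ell+\Box u$, and let $\Theta$ solve $\mc T\Theta=0$ with $\Theta=1$ at $s=0$. We cut $\Theta$ off near the ends, where $x>3\delta$. A \emph{dust} is a tensor
\[
T=A^2\,\ud u\otimes\ud u,\qquad A=\Theta\,A_0(y),
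\]
with $A_0$ real, slow and compactly supported. It is traceless, and $\dv T=0$ in $\Omega_{2\delta}$. It is \emph{based in} a set if that set contains $\{0\}\times\supp A_0$. By \eqref{tube}, a dust based in $\{x\ge a'\}$ is supported there.

\subsubsection*{The Main Estimate}

Let $\varphi=\varphi(x)$ satisfy $\varphi(a)=0$ and $\varphi'=\tau\beta(x)$. Here $1\le\beta\le d^{-2}$, all derivatives of $\beta$ are $\lap1$, and
\[
\beta=1\ \text{ for }x\ge a-d/8,\qquad \beta=d^{-2}\ \text{ for }x\le a-d/4.
\]
Thus $e^\varphi\prec1$ on $\mc U_0$, while $e^\varphi=O(\lambda^{-\infty})$ with all its derivatives for $x\le a-d/2$. Let $\chi_0(x)$ equal $1$ for $x\ge a-d/2$ and $0$ for $x\le a-3d/4$. Let $\chi_1$ equal $1$ on $\Omega_{2\delta}\cap\{x\ge a-7d/8\}$, with support in $\{x\ge a-d\}$ and in a fixed compact subset of the interior of $\mc U_0$. For any field $v$ and operator $Q$, write
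\[
\tilde v=\chi_0e^\varphi v,\qquad Q_\varphi=e^\varphi Qe^{-\varphi}.
\]
Let $p=\lceil100\kappa^2\rceil$ and $\nu\in[\lambda,\lambda^2]$. With $\la\eta\ra=(1+|\eta|^2)^{1/2}$, set
\begin{equation}\label{weight}
m(\eta)=\la h\eta\ra^3\la\eta/\lambda\ra^{p}\la\eta/\nu\ra^{-2p},\qquad \|v\|_s=\|\la hD\ra^sm(D)v\|_{L^2}.
\end{equation}
The dual norm of $\|\cdot\|_s$ is denoted $\|\cdot\|_s^*$.

\begin{proposition}\label{carleman}
Let $g$ be $(\lambda,\kappa,a,b)$-approximate. There are dusts $T_\alpha$, whose number is $\prec1$ and which are based in $\Omega_{b-d}\cap\{x\ge a-d\}$, such that every tangential $k\in C_c^\infty(\Omega_{b-2d})$ satisfies
\begin{equation}\label{main}
\|\tilde k\|_1\prec\|\chi_1Pk\|_2+\max_\alpha\big(-\la T_\alpha,k\ra\big)_++\lambda^{-3\kappa/4}\|\chi_1k\|_{10}.
\end{equation}
\end{proposition}

\subsection{Proof of the Estimate I: Preliminary Bounds}

Put $\Pi_R=\psi(hD/R)$ and $[f]=\|f\|_{C^{25}}+\lambda^{-3p}\|f\|_{C^{3p+25}}$. For slow $f$ we have $[f]\lesssim\|f\|_{C^{25}}+\lambda^{-1}$.

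\begin{lemma}\label{comm}
Let $|s|\le15$, $\Lambda=\la hD\ra^sm(D)$, $1\le R\lap1$ and $|\alpha|\le2$. Then $\|fv\|_s\lesssim[f]\|v\|_s$, and
\[
\|[\Lambda,f(h\partial)^\alpha]v\|_{L^2}\lesssim h[f]\|v\|_{s+|\alpha|-1},\qquad
\|[\Pi_R,f(h\partial)^\alpha]v\|_{L^2}\lap h[f]\|v\|_0.
\]
If $f$ is slow, and $f_1$ is either $f$ or $(1-\Pi_R)f$, then
\begin{equation}\label{slow}
\|f_1\|_0^*\lesssim\|f_1\|_{L^2}+\lambda^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu(\eta)=\la\eta\ra^{22}\la\eta/\lambda\ra^{3p}$, so that $\sum|\hat f|\mu\lesssim[f]$. We have $|\nabla\Lambda(\eta)|\lesssim h\la h\eta\ra^{-1}\Lambda(\eta)$. Peetre's inequality then gives
\[
\Lambda(\eta)\lesssim\Lambda(\eta')\mu(\eta-\eta'),\qquad
|\Lambda(\eta)-\Lambda(\eta')|\lesssim h\la h\eta'\ra^{-1}\Lambda(\eta')\mu(\eta-\eta').
\]
Next, $\psi(h\eta/R)-\psi(h\eta'/R)$ is $O(h|\eta-\eta'|)$, and vanishes unless $|\eta'|\le2R\tau+|\eta-\eta'|$. Since $1/m(\eta')\le\la\eta'/\lambda\ra^p$, its product with $\la h\eta'\ra^2/m(\eta')$ is $\lap h\mu(\eta-\eta')$. The three operator bounds follow from Young's inequality. The bound on $1/m$ also gives $\|f_1\|_0^*\lesssim\|f_1\|_{L^2}+\lambda^{-p}\|f\|_{H^p}$, which proves \eqref{slow}.
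\end{proof}

\begin{lemma}\label{scalar}
For smooth functions $v$ supported in $\mc U_0$,
\begin{align}
\tau\|v\|_1&\lap\|N_\varphi v\|_1,\label{ode}\\
\tau^{3/2}\|v\|_1&\lap\|\Box_\varphi v\|_0+\tau^{3/2}\|v\|_0.\label{wave}
\end{align}
\end{lemma}

\begin{proof}
Extend $N$ to the torus, and extend $\varphi'$ to a function $\ge\tau$. Since $N_\varphi=N-\varphi'$, integration by parts gives $\tau\|v\|_{L^2}\lesssim\|N_\varphi v\|_{L^2}$. Apply this to $\la hD\ra m(D)v$. The commutator is $\lap\|v\|_1$ by Lemma \ref{comm}, and is absorbed. This proves \eqref{ode}.

For \eqref{wave}, write $\Box_\varphi=Q_1+Q_2$ with $Q_1=\Box+\varphi'^2$ and $Q_2=-2\varphi'N-\Box\varphi$. For real $v$, with $L^2$ norms taken with respect to $\ud\mathrm{vol}_g$,
\[
\|\Box_\varphi v\|^2=\|Q_1v\|^2+\|Q_2v\|^2+\int\Big(4\nabla^2\varphi(\nabla v,\nabla v)+\big(4\varphi''\varphi'^2-\Box\Box\varphi\big)v^2\Big).
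\]
By (C3), Finsler's lemma and a partition of unity, there is a fixed smooth function $f$ such that $\nabla^2x+fg+C\,\ud x^2$ is uniformly positive definite. Hence
\[
\nabla^2\varphi(\nabla v,\nabla v)\ge c\tau|\partial v|^2-\varphi'f\,g(\nabla v,\nabla v)-\tau L^C(Nv)^2.
\]
The two unfavorable terms satisfy
\begin{align*}
\Big|\int\varphi'f\,g(\nabla v,\nabla v)\Big|&=\Big|\int\varphi'fv\,(Q_1v-\varphi'^2v)-\tfrac12\int\Box(\varphi'f)v^2\Big|\\
&\le\tfrac18\|Q_1v\|^2+\tau^3L^C\|v\|^2,\\
\tau\|Nv\|^2&\lap\tau^{-1}\|Q_2v\|^2+\tau\|v\|^2.
\end{align*}
Therefore $\tau\|\partial v\|^2\lap\|\Box_\varphi v\|^2+\tau^3\|v\|^2$. We apply this to $\chi\,m(D)v$, where $\chi$ is a fixed cutoff equal to $1$ on $\mc U_0$ and supported near it. By Lemma \ref{comm}, $[\Box_\varphi\chi,m(D)]v$ is $\lap\tau\|v\|_1$ in $L^2$. Also, $(1-\chi)m(D)v$ and its $h\partial$-derivatives are $\lap h\|v\|_0$. Both errors are absorbed.
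\end{proof}

For a covector $\xi$, put $\xi'=\xi-\xi(N)\ud x$. If $\xi'$ is spacelike, there are exactly two future null vectors $v_\pm$ of coordinate length one with $v_\pm(x)=\xi(v_\pm)=0$. We label them using the orientation. Let $\mathsf p(z,\xi)$ be the semiclassical principal symbol of $h^2P_\varphi$.

\begin{lemma}\label{symbol}
Let $|\xi|\lap1$, and let $k$ be a complex symmetric tensor at $z$. Then
\[
|k|\lap|\mathsf pk|+|k(N,\cdot)|+\sum_\pm|k(v_\pm,v_\pm)|,
\]
and the last sum can be omitted if $g(\xi',\xi')\le\frac12$.
\end{lemma}

\begin{proof}
We may assume that $k$ is tangential. Put $\zeta=\xi+i\beta\,\ud x$, so that $|\zeta(N)|\ge1$. By \eqref{linric},
\[
2I\mathsf pk=g(\zeta,\zeta)k-\zeta\otimes V-V\otimes\zeta,\qquad V=k(\zeta^\sharp,\cdot)-\tfrac12\zeta\tr k.
\]
Contracting with $N$ twice, and then once, gives $|V|\lap|\mathsf pk|$. Now $V(N)=-\frac12\zeta(N)\tr k$ and $k(\zeta^\sharp,\cdot)=k(\xi'^\sharp,\cdot)$. Hence
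\[
|\tr k|+|k(\xi'^\sharp,\cdot)|+|g(\zeta,\zeta)||k|\lap|\mathsf pk|.
\]
If $g(\xi',\xi')\le\frac12$, then $g(\zeta,\zeta)=g(\xi',\xi')+(\xi(N)+i\beta)^2$ has modulus at least $\frac14$, and we are done. Otherwise $v_+,v_-,\xi'^\sharp$ form a basis of $\ker\ud x$ with condition number $\lap1$. The identity
\[
\tr k=\frac{2k(v_+,v_-)}{g(v_+,v_-)}+\frac{k(\xi'^\sharp,\xi'^\sharp)}{g(\xi',\xi')}
\]
controls $k(v_+,v_-)$. The only remaining components are $k(v_\pm,v_\pm)$.
\end{proof}

\subsection{Proof of the Estimate II: The Main Derivation}

Fix $k$ as in Proposition \ref{carleman}. We write $\Err$ for any quantity which is
\[
\prec\|\chi_1Pk\|_2+\lambda^{-3\kappa/4}\|\chi_1k\|_{10}.
\]

\subsubsection{High frequencies}

\begin{lemma}\label{high}
There is $R$, with $1\le R\lap1$ and independent of $k$, such that
\[
\|\tilde k\|_1\lap\|\Pi_R\tilde k\|_{L^2}+\Err.
\]
\end{lemma}

\begin{proof}
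The field $N$ is a unit geodesic field for every metric $g+sk$ with $s$ small. Fix a $g$-orthonormal frame on $\{x=4\delta\}$, and transport it along $N$ with the connection of $g+sk$. Let $\theta^A$ be the dual coframe, $\omega^A{}_B$ the connection forms, and $R^A{}_{BCD}$ the frame components of the curvature. Then $\omega(N)=0$, and $c^A=\theta^A(N)$ is independent of $s$. The structure equations give
\[
\mc L_N\theta^A=\ud c^A+\omega^A{}_Bc^B,\qquad \mc L_N\omega^A{}_B=R^A{}_{BCD}\,c^C\theta^D.
\]
Let $\dot\theta,\dot\omega,W$ be the $s$-derivatives of $\theta,\omega,R$ at $s=0$, and put $Y=(\dot\theta,\dot\omega)$. They vanish for $\varrho\ge b-2d$, because $N(\varrho)>0$. We write $\mc F(\cdots)$ for linear expressions with slow, uniformly bounded coefficients. In components,
\begin{equation}\label{sys1}
N\dot\theta=\mc F(\dot\theta,\dot\omega),\qquad N\dot\omega=\mc F(\dot\theta,\dot\omega,W),\qquad k=\mc F(\dot\theta).
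\end{equation}
For any metric, the Bianchi identities express $\nabla^\mu\nabla_\mu\Rm$ through $\nabla^2\Ric$ and $\Rm*\Rm$. In a frame, the coefficients of the tensor wave operator involve only $\theta,\omega$ and their first derivatives. Differentiating in $s$ gives
\begin{equation}\label{sys2}
\Box W=\mc F(W,\partial W,Y,\partial Y)+\mc F(\nabla^2\mc Rk)+\sum_{j\le2}\nabla^{2-j}\Ric*\nabla^jk.
\end{equation}

We multiply these equations by $\chi_0e^\varphi$. The last two terms of \eqref{sys2} contribute $\Err$ in $\|\cdot\|_0$, by \eqref{ric} and Lemma \ref{comm}. The terms in which a derivative falls on $\chi_0$ are also $\Err$, for the following reason. They carry a factor $O(\lambda^{-\infty})$. On $\supp\chi_0$, the fields $Y,W$ are obtained from $\chi_1k$ by at most two differentiations and by integration along $N$. These operations map $H^{\sigma+2}$ to $H^\sigma$ with norm polynomial in $\lambda$. Finally,
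\[
\la h\eta\ra^3\la\eta\ra^{-p}\le m(\eta)\lesssim\lambda^{4p}\la\eta\ra^{3-p},
\]
so all such terms are $O(\lambda^{-\infty})\|\chi_1k\|_{10}$.

From \eqref{ode} and \eqref{sys1} we obtain
\begin{equation}\label{tr}
\tau^2\|\tilde{\dot\theta}\|_1+\tau\|\tilde{\dot\omega}\|_1\lap\|\tilde W\|_1+\Err.
\end{equation}
From \eqref{wave} and \eqref{sys2},
\[
\tau^{3/2}\|\tilde W\|_1\lap\tau\big(\|\tilde W\|_1+\|\tilde Y\|_1\big)+\tau^{3/2}\|\tilde W\|_0+\Err.
\]
The first term on the right is absorbed, using \eqref{tr}. By interpolation, $\|\tilde W\|_1\lap\|\tilde W\|_{-2}+\Err$. Now $W$ is a second-order differential operator applied to $k$, plus $\mc F(\dot\theta)$. Thus
\[
\|\tilde W\|_{-2}\lap\tau^2\|\tilde k\|_0+\|\tilde{\dot\theta}\|_0+\Err.
\]
Using \eqref{tr} twice more, we get $\|\tilde W\|_1\lap\tau^2\|\tilde k\|_0+\Err$, and then $\|\tilde k\|_1\lap\|\tilde k\|_0+\Err$. Finally, $\|\tilde k\|_0\le\|\Pi_R\tilde k\|_0+R^{-1}\|\tilde k\|_1$. We take $R$ to be a large power of $L$, and note that $m\lap1$ on the support of $\psi(h\,\cdot/R)$.
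\end{proof}

\subsubsection{Low frequencies}

Let $\chi_2$ equal $1$ on $\Omega_{b-2d}\cap\supp\chi_0$, with support in $\Omega_{b-3d/2}\cap\{x>a-4d/5\}$. Let $\Xi(z,\xi)$ be a cutoff, with all derivatives $\lap1$, such that
\begin{align*}
\Xi=1\ \text{ on }&\{z\in\supp\chi_2,\ |\xi|\le2R,\ g(\xi',\xi')\ge\tfrac12\},\\
\supp\Xi\subset{}&\{z\in\Omega_{b-5d/4},\ x(z)>a-5d/6,\ |\xi|\le3R,\ g(\xi',\xi')\ge\tfrac14\}.
\end{align*}
For $(z,\xi)\in\supp\Xi$ and either sign, consider the tube of $(z,v_\pm)$. Since $\xi(v_\pm)=0$, there is a linear function $\Psi$ of $y$ with $\ud\Psi(z)=\xi$. Fix a real $\chi_*\in C_c^\infty(\R^3)$ with $\chi_*(0)=1$, and define
\[
T^0=\Theta^2e^{\varphi(x(0,y))}\chi_*(y/\sqrt h)^2\,\ud u\otimes\ud u.
\]
Since $\sqrt h\ll d$, this is a dust based in $\Omega_{b-d}\cap\{x\ge a-7d/8\}$. By \eqref{tube},
\begin{equation}\label{gauss}
e^{\varphi(x(0,y))-\varphi(x(s,y))}=e^{-s^2q_1/h},
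\end{equation}
where $q_1\ge c$ and the derivatives of $q_1$ are $\lap1$. In particular $T^0=O(\lambda^{-\infty})$ on $\supp(1-\chi_0)$. Therefore
\begin{equation}\label{pair}
\la fT^0,k\ra=\la fe^{-\varphi}T^0,\tilde k\ra+\Err\quad\text{for slow }f.
\end{equation}

\begin{lemma}\label{low}
With the supremum taken over $\supp\Xi$ and both signs,
\[
\|\tilde k\|_1\lap h^{-5}\sup\big|\la e^{i\Psi/h}T^0,k\ra\big|+\Err.
\]
\end{lemma}

\begin{proof}
Let $\Phi=\Phi^\pm_{z,\xi}$ be the coordinate matrix of $h^{-1}e^{i\Psi/h}e^{-\varphi}T^0$, with raised indices and multiplied by $|\det g|^{1/2}$. Write
\[
\Phi(z+\sqrt h\,\sigma)=h^{-1}e^{i\xi\cdot\sigma/\sqrt h}F^\pm_{z,\xi}(\sigma).
\]
On the support, $|\sigma|\lesssim1+|s|/\sqrt h$. The function $\Psi/h-\xi\cdot\sigma/\sqrt h$ and its derivatives in $(\sigma,z,\xi)$ are $\lap\la\sigma\ra^2$. By \eqref{gauss}, $F^\pm$ and its $(z,\xi)$-derivatives are therefore Schwartz in $\sigma$, with seminorms $\lap1$ to the orders needed. Moreover,
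\[
F^\pm=f^\pm\,v_\pm\otimes v_\pm+O(h^{1/2}L^C)
\]
in these seminorms, with $f^\pm$ scalar and $\|f^\pm\|_{L^2}\gtrsim L^{-C}$. Using the coordinate inner product, define
\[
\mc Ak'=\sum_\pm(2\pi h)^{-4}\iint\Xi^2\,(k',\Phi^\pm_{z,\xi})_{L^2}\,\Phi^\pm_{z,\xi}\,\ud z\,\ud\xi.
\]
Applying $\mc A$ to plane waves shows that $\mc A=\Op_h(\mathsf a)$, where
\[
\mathsf a(z,\xi)=\sum_\pm(2\pi)^{-4}\iint\Big[\Xi^2F^\pm(\sigma)\hat F^\pm(\rho)^*\Big]_{(z-\sqrt h\sigma,\ \xi-\sqrt h\rho)}e^{-i\sigma\cdot\rho}\,\ud\sigma\,\ud\rho.
\]
The subscript indicates the values of the parameters. The derivatives of $\mathsf a$ are $\lap1$. Freezing the parameters and using Plancherel's theorem,
\[
\overline{k}\cdot\mathsf a(z,\xi)k=\Xi^2\sum_\pm\|f^\pm\|_{L^2}^2\,|k(v_\pm,v_\pm)|^2+O(h^{1/2}L^C)|k|^2
\]
for any constant tensor $k$. By Lemma \ref{symbol}, the map $k\mapsto(\mathsf pk,\,k(N,\cdot),\,\mathsf ak)$ has a left inverse of norm $\lap1$ on $\supp\chi_2\times\{|\xi|\le2R\}$. Multiply this inverse by $\chi_2(z)\psi(\xi/R)$, which gives a symbol with derivatives $\lap1$, and quantize it. The semiclassical composition and $L^2$ boundedness theorems \cite[Ch.~4--5]{Zw} yield, for all $k'$,
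\[
\|\chi_2\Pi_Rk'\|_{L^2}\lap\|h^2P_\varphi k'\|_{L^2}+\|k'(N,\cdot)\|_{L^2}+\|\mc Ak'\|_{L^2}+h\|k'\|_{L^2}.
\]
Here the coefficients of $P_\varphi$ and $N$ are cut off outside a neighborhood of $\mc U_0$.

Take $k'=\Pi_{4R}\tilde k$. Then $\Pi_Rk'=\Pi_R\tilde k$ and $\|k'\|_{L^2}\lap\|\tilde k\|_0$. We commute $\Pi_R$ with $\chi_2$, and $\Pi_{4R}$ with $h^2P_\varphi$ and $N$, using Lemma \ref{comm}. This gives
\[
\|\Pi_R\tilde k\|_{L^2}\lap h^{-4}\sup|(k',\Phi)_{L^2}|+h\|\tilde k\|_0+\Err.
\]
Since $|\xi|\le3R$, the decay of $\hat F^\pm$ and \eqref{slow} give $\|(1-\Pi_{4R})\Phi\|_0^*\lesssim h^6$. So we may replace $k'$ by $\tilde k$ in the supremum. The lemma now follows from \eqref{pair} and Lemma \ref{high}.
\end{proof}

\subsubsection{Positivity}

\begin{lemma}\label{pos}
We have $|\la T^0,k\ra|\lesssim h^6\|\tilde k\|_0+\Err$.
\end{lemma}

\begin{proof}
Say that a tensor has order $\gamma$ if its $j$-th derivatives are $\lap h^{\gamma-j/2}$ for all the $j$ needed below. By \eqref{gauss}, $e^{-\varphi}T^0$ has order $0$. If $X$ is tangential of order $\gamma$, then \eqref{linric} gives
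\[
\big(h^2e^{-\varphi}Pe^\varphi X\big)^\top=\tfrac12\beta^2\big(g^\top\tr X-X\big)+\text{terms of order }\gamma+\tfrac12.
\]
The leading map has eigenvalues $-\beta^2/2$ and $\beta^2$ on tangential tensors, so it is invertible. Inverting it fourteen times, we find a slow tangential $X$, supported in $\supp T^0$, such that
\[
\big(e^{-\varphi}T^0-h^2e^{-\varphi}Pe^\varphi X\big)^\top
\]
is slow and has order $7$. As $\tilde k$ is tangential and $P$ is self-adjoint, \eqref{slow} gives
\[
\la e^{-\varphi}T^0,\tilde k\ra=\la X,h^2P_\varphi\tilde k\ra+O(h^6)\|\tilde k\|_0.
\]
The first term on the right is $\Err$, and \eqref{pair} completes the proof.
\end{proof}

\subsubsection{Completion of the proof}

For $\vartheta\in\{0,\frac\pi2,\pi,\frac{3\pi}2\}$, the tensor
\[
T_\vartheta=\big(1+\cos(\Psi/h+\vartheta)\big)T^0=2\cos^2\Big(\frac{\Psi/h+\vartheta}2\Big)T^0
\]
is a dust. Any complex number $Z$ satisfies $|Z|\le\sqrt2\max_\vartheta\mathrm{Re}(-e^{i\vartheta}Z)$. Hence
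\[
\big|\la e^{i\Psi/h}T^0,k\ra\big|\le\sqrt2\max_\vartheta\big(-\la T_\vartheta,k\ra\big)+\sqrt2\,|\la T^0,k\ra|.
\]
The map $(z,\xi)\mapsto e^{-\varphi}T_\vartheta\in L^2$ is Lipschitz with constant $\lesssim\tau^C$. By \eqref{slow} and \eqref{pair}, we may restrict $(z,\xi)$ to a net with $\lesssim\tau^C$ points, at the cost of an error $O(h^6)\|\tilde k\|_0+\Err$. Let the $T_\alpha$ be the dusts $T_\vartheta$ attached to this net. Lemmas \ref{low} and \ref{pos} then give
\[
\|\tilde k\|_1\lap h^{-5}\max_\alpha\big(-\la T_\alpha,k\ra\big)_++h\|\tilde k\|_0+\Err.
\]
Absorbing the middle term proves Proposition \ref{carleman}. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:proof}

\subsection{Solving the linearized equations}

Put $\tn F=(\nu/\lambda)^p\|F\|_0^*$.

\begin{proposition}\label{solve}
Let $g$ and $T_\alpha$ be as in Proposition \ref{carleman}. Let $F$ be a smooth symmetric tensor supported in $\mc U_0\cap\{x\ge a\}$. There exist numbers $c_\alpha\ge0$ and a symmetric tensor $G$, supported in $\supp\chi_1$, such that
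\begin{gather*}
\sum c_\alpha\prec(\lambda/\nu)^p\tn F,\qquad \|G\|_{C^n}\prec\nu^{n+8}\tn F\quad(n\le p-20),\\
\Big\|PG-\sum c_\alpha T_\alpha-F\Big\|_{C^0(\Omega_{b-2d})}\prec\lambda^{-2\kappa/3}\tn F+\|\dv F\|_{C^1(\Omega_{b-2d})}.
\end{gather*}
\end{proposition}

\begin{proof}
Since $e^{-\varphi}\prec1$ for $x\ge a-d/8$, Lemma \ref{comm} gives $|\la F,k\ra|\prec\|F\|_0^*\|\tilde k\|_1$. By \eqref{main}, $\la F,k\ra$ is bounded above by a sublinear function of the triple
\[
\big(\chi_1Pk,\ (-\la T_\alpha,k\ra)_\alpha,\ \chi_1k\big).
\]
The Hahn--Banach theorem therefore gives $G'$, $G''$ and $c_\alpha$ such that
\[
\la F,k\ra=\la G',\chi_1Pk\ra-\sum c_\alpha\la T_\alpha,k\ra+\la G'',\chi_1k\ra
\]
for all tangential $k\in C_c^\infty(\Omega_{b-2d})$, with
\[
\|G'\|_2^*+\sum|c_\alpha|+\lambda^{3\kappa/4}\|G''\|_{10}^*\prec\|F\|_0^*.
\]
The $c_\alpha$ are non-negative, because only positive parts enter \eqref{main}. Put $G=\chi_1G'$. By \eqref{weight},
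\[
1/m(\eta)\ge(\lambda/\nu)^p\la h\eta\ra^{-3}\la\eta/\nu\ra^p.
\]
Sobolev's inequality gives the bound for $G$, as well as $\|G''\|_{C^2}\prec\lambda^{-3\kappa/4}\nu^{18}\tn F$.

Let $E=PG-\sum c_\alpha T_\alpha-F$. In $\Omega_{b-2d}$ we have $E^\top=-(\chi_1G'')^\top$. Also $\dv E=\dv PG-\dv F$, and \eqref{bianchi} and \eqref{ric} give $\|\dv PG\|_{C^1}\prec\lambda^{8-\kappa}\nu^{10}\tn F$. Let $E_N$ be the tangential part of $E(N,\cdot)$. Since $N$ is geodesic,
\[
\nabla_NE_N=(\dv E)^\top+\mc F(E^\top,\partial E^\top,E_N),\qquad NE(N,N)=(\dv E)(N)+\mc F(E,\partial E_N).
\]
Integral curves of $N$, followed backwards, stay in $\Omega_{b-2d}$ until they reach $\{x<a-d\}$, where $E=0$. Integrating the first equation in $C^1$ and then the second gives $\|E\|_{C^0}\lesssim\|E^\top\|_{C^2}+\|\dv E\|_{C^1}$. As $\kappa$ is large, this is the required bound.
\end{proof}

\subsection{High-frequency waves}

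From now on,
\[
\epsilon=\frac1{10\kappa},\qquad \nu=\lambda^{1+\epsilon},\qquad \lambda_+=\lambda^{1+2\epsilon}.
\]
The next lemma is the classical geometric optics construction \cite{CB}, carried out on a background that is only approximately vacuum. On a tube, fix orthonormal spacelike fields $e_1,e_2$, orthogonal to $\ell$ and parallel along it.

\begin{lemma}\label{wkb}
Let $T=A^2\ud u\otimes\ud u$ be a dust based in $\Omega_{b-d}$. There are slow tensors $B_0,\dots,B_{20}$, supported in $\supp T$, with $B_0=2A(e_1\otimes e_1-e_2\otimes e_2)$, such that for all $\nu_*\in[\nu,2\nu]$,
\[
w=\mathrm{Re}\Big(e^{i\nu_*u}\sum_{j=0}^{20}\nu_*^{-1-j}B_j\Big)
\]
satisfies $Pw=\mathrm{Re}(e^{i\nu_*u}r)$, where $\|r\|_{C^n(\Omega_{b-d})}\prec\lambda^{n-20}$ for all $n$.
\end{lemma}

\begin{proof}
We work with the complex sum, and ignore the cutoff at the ends, which lie outside $\Omega_{2\delta}$. Put $B_{-1}=B_{21}=0$ and
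\[
V_j=i(IB_j)(\ell,\cdot)+\dv IB_{j-1},
\]
so that $V=\dv Iw=e^{i\nu_*u}\sum_{j=0}^{21}\nu_*^{-j}V_j$. We have $\mc TB_0=0$ and $V_0=0$. For $1\le j\le20$, solve $i\mc TB_j+\mc WB_{j-1}=0$, with data at $s=0$ chosen so that $V_j=0$ there. This is possible because $B\mapsto(IB)(\ell,\cdot)$ is surjective. Then $\mc Ww=e^{i\nu_*u}\nu_*^{-21}\mc WB_{20}$.

Applying $\dv I$ to \eqref{linric} and using \eqref{bianchi}, we get
\[
\Box V=\dv I\mc Ww+\Ric*\nabla w+\nabla\Ric*w.
\]
Compare powers of $\nu_*$. For $j\le20$, the expression $i\mc TV_j+\Box V_{j-1}$ is linear in $\Ric$ and $\nabla\Ric$, with slow coefficients. Each generator meets $\Omega_{b-d}$ in an interval containing $s=0$. By \eqref{ric} and induction, $\|V_j\|_{C^n(\Omega_{b-d})}\prec\lambda^{n+C-\kappa}$ for $j\le20$, with $C$ absolute. Substituting into \eqref{linric} proves the lemma.
\end{proof}

Let $Q(w,w)$ be the quadratic term in the Taylor expansion of $\Ric(g+w)$.

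\begin{lemma}\label{quad}
Let $T_\alpha$ be dusts as in Lemma \ref{wkb}, whose number is $\prec1$, and let $c_\alpha\ge0$. One can choose the frequencies $\nu_\alpha\in[\nu,2\nu]$ of the corresponding waves $w_\alpha$ so that
\begin{equation}\label{cross}
\big\|f\,e^{i(\nu_\alpha u_\alpha\pm\nu_\beta u_\beta)}\big\|_{H^{-3}}\prec\nu^{-1/2}\|f\|_{C^3}
\end{equation}
for all $f$ supported in $\supp T_\alpha\cap\supp T_\beta$, unless $\alpha=\beta$ and the sign is $-$. With this choice, $w=\sum\sqrt{c_\alpha}\,w_\alpha$ satisfies
\[
\Big\|Q(w,w)+\sum c_\alpha T_\alpha\Big\|_{H^{-3}}\prec\nu^{-1/2}\sum c_\alpha.
\]
\end{lemma}

\begin{proof}
Choose the $\nu_\alpha$ independently and uniformly at random. Let $\chi_{\alpha\beta}$ be the indicator function of $\supp T_\alpha\cap\supp T_\beta$. Consider a Fourier coefficient of $\chi_{\alpha\beta}e^{i(\nu_\alpha u_\alpha\pm\nu_\beta u_\beta)}$ as a function of $\nu_\alpha$. It is the Fourier transform of the push-forward of a bounded function under the submersion $u_\alpha$ (or $2u_\alpha$, if $\alpha=\beta$). By Plancherel's theorem, its mean square is $\lesssim\nu^{-1}$. Since $\sum_\eta\la\eta\ra^{-6}<\infty$, the expected square of the $H^{-3}$ norm is $\lesssim\nu^{-1}$. Summing over all pairs gives a choice for which \eqref{cross} holds.

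Up to an error $\prec\nu^{-1}\sum c_\alpha$ in $C^0$, both derivatives in $Q(w,w)$ fall on exponentials, and only the amplitudes $B_0$ contribute. The cross terms and second harmonics are controlled by \eqref{cross}. The remaining terms are algebraic in $g$, $\ud u_\alpha$ and $B_0$ at each point, so they can be computed on a plane wave. The metric
\[
-2\,\ud u\,\ud v+(1+f(u))\,\ud y_1^2+(1-f(u))\,\ud y_2^2
\]
has Ricci tensor $(ff''+\frac12f'^2)\,\ud u^2$, up to cubic terms. For $f=2A\nu_*^{-1}\cos(\nu_*u)$ with $A$ constant, its mean value is $-A^2\ud u^2$.
\end{proof}

\subsection{The inductive step}

To make the final metric non-trivial, we allow a fixed finite family of dusts for $g_0$, called \emph{seeds}, to be inserted at the first step. They are based in $\Omega_\delta\cap\{x\ge a\}$.

\begin{proposition}\label{step}
For each large $\kappa$ there is $\lambda_*(\kappa)$ with the following property. Let $g$ be $(\lambda,\kappa,a,b)$-approximate, with $\lambda\ge\lambda_*(\kappa)$, $a>-\delta$ and $b-2d>\delta$. Then there is a smooth $\Delta$, supported in $\mc U_0\cap\{x\ge a-3d\}$, such that
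\begin{gather}
\|\Ric(g+\Delta)\|_{H^{-3}(\Omega_{b-2d})}\le\lambda_+^{-\kappa-1/10},\label{gain}\\
\|\Delta\|_{C^n}\le A_n\lambda_+^{n-\kappa/4}\ \text{ for all }n,\qquad \|\Delta\|_{C^3}\le\lambda^{-\kappa/2+2+3\epsilon}.\label{incr}
\end{gather}
Moreover $\|\Delta-w\|_{C^3}\le\lambda^{-\kappa/2}$, where $w$ is as in Lemma \ref{quad} with $\sum c_\alpha\prec\lambda^{-\kappa}$. If $g=g_0$, the seeds can be included among the dusts of $w$, with coefficients $\lambda^{-\kappa}$.
\end{proposition}

\begin{proof}
\emph{Cancelling the error.} Let $\chi\in C_c^\infty(\Omega_b)$ equal $1$ on $\Omega_{b-d}\cap\{x\ge-2\delta\}$. Let $F_1=-\chi I\Ric(g)$, and add $\lambda^{-\kappa}$ times the sum of the seeds if they are present. Then $\dv F_1=0$ in $\Omega_{b-2d}$. We apply Proposition \ref{solve} with the parameter $\nu$ in \eqref{weight} replaced by $\lambda$. For this choice \eqref{approx} gives $\tn{F_1}\prec\lambda^{-\kappa}$, by splitting at frequency $\lambda^{1+\gamma}$. We obtain $G_1$ and $c_\alpha\ge0$. Counting the seeds among the $T_\alpha$, we have
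\begin{equation}\label{first}
\Ric(g)+\mc RG_1=\sum c_\alpha T_\alpha+O(\lambda^{-\kappa-1})\quad\text{in }C^0(\Omega_{b-2d}),
\end{equation}
with $\sum c_\alpha\prec\lambda^{-\kappa}$ and $\|G_1\|_{C^n}\prec\lambda^{n+8-\kappa}$ for $n\le p-20$. Let $w$ be the wave given by Lemma \ref{quad}. It is supported in $\{x\ge a-d\}$, and $\|w\|_{C^n}\prec\lambda^{-\kappa/2}\nu^{n-1}$ for all $n$.

\emph{Correcting the wave.} Let $\chi'\in C_c^\infty(\Omega_{b-d})$ equal $1$ on $\Omega_{b-2d}\cap\{x\ge-2\delta\}$, and put $F_2=-\chi'Pw$. We now use \eqref{weight} with $\nu=\lambda^{1+\epsilon}$. By Lemma \ref{wkb}, each integration by parts against the phases gains a factor $\prec\lambda/\nu$. So $\hat F_2(\eta)=O(\lambda^{-\infty})$ for $|\eta|\le c\nu$. For $|\eta|\ge c\nu$ we have $(\nu/\lambda)^p/m(\eta)\lesssim\la\eta/\nu\ra^p$. Therefore
\[
\tn{F_2}\prec\lambda^{-\kappa/2-20}.
\]
By \eqref{bianchi} and \eqref{ric}, $\|\dv F_2\|_{C^1(\Omega_{b-2d})}\prec\lambda^{10-3\kappa/2}$. Apply Proposition \ref{solve} with $a-d$ in place of $a$. This time the dusts are negligible, since $(\lambda/\nu)^p\le\lambda^{-10\kappa}$. We obtain $G_2$, supported in $\{x\ge a-2d\}$, with
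\begin{equation}\label{second}
\mc R(w+G_2)=O(\lambda^{-\kappa-1})\quad\text{in }C^0(\Omega_{b-2d}),
\end{equation}
and $\|G_2\|_{C^n}\prec\nu^{n+8}\lambda^{-\kappa/2-20}$ for $n\le p-20$. In particular $\|G_2\|_{C^3}\le\lambda^{-\kappa/2-8}$.

\emph{The new error.} Put $G=G_1+w+G_2$. The quadratic terms in $\Ric(g+G)$ other than $Q(w,w)$, and all terms of higher order, are $O(\lambda^{-\kappa-1})$ in $C^0$. By \eqref{first}, \eqref{second} and Lemma \ref{quad},
\[
\|\Ric(g+G)\|_{H^{-3}(\Omega_{b-2d})}\prec\lambda^{-\kappa-1/2}.
\]

\emph{Smoothing.} Let $\Delta=\chi_3\,\psi(D/\lambda_+)G$. Here $\chi_3$ is the product of a fixed cutoff supported in $\mc U_0$ with a fixed function of $(x-a)/d$, where $x$ is the original function. It equals $1$ on $\supp G$ and vanishes for $x\le a-3d$. With $n=p-20$,
\[
\|\Delta-G\|_{C^3}\prec\lambda_+^{3-n}\|G\|_{C^n}\prec\lambda_+^3\nu^8(\nu/\lambda_+)^n\le\lambda^{-2\kappa}.
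\]
Since $(1+2\epsilon)(\kappa+\frac1{10})<\kappa+\frac13$, we obtain \eqref{gain}. Bernstein's inequality gives $\|\Delta\|_{C^n}\le A_n\lambda_+^n\|G\|_{C^0}$ for all $n$, with $A_n$ depending only on $\psi$, $x$ and $\mc U_0$. Also $\|G\|_{C^0}\le\lambda_+^{-\kappa/4}$. The $C^3$ bounds follow from those for $G_1$, $G_2$ and $w$.
\end{proof}

\subsection{Convergence}

Let $a$, $\mc V$ and $z_*$ be as in Theorem \ref{thm3}. We first choose the seeds. Let $\mathfrak k$ be the finite-dimensional space of Killing fields of $(\mc U,g_0)$. Suppose $Z_0\in\mathfrak k$ is orthogonal to every null vector $v$ with $v(x)=0$ over the open set $\mc V\cap\{x>a\}$. Then $Z_0=f\nabla x$ there, and Killing's equation gives $f\,\nabla^2x(v,v)=0$. By (C3), $Z_0=0$. Hence there are finitely many such vectors $v_i$, at points $z_i\in\mc V\cap\{x>a\}$, with
\begin{equation}\label{seed}
\sum_ig_0(Z_0,v_i)^2>0\qquad\text{for all }Z_0\in\mathfrak k\setminus\{0\}.
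\end{equation}
As seeds we take dusts in the tubes of $(z_i,v_i)$, non-zero at $z_i$ and based in $\Omega_\delta\cap\{x\ge a_0\}$ for some $a_0\in(a,\delta)$.

Fix a large $\kappa_0\ge4(n_0+1)$, put $b_0=2\delta$, and let $\lambda_0$ be large. The metric $g_0$ is $(\lambda_0,\kappa_0,a_0,b_0)$-approximate. We apply Proposition \ref{step} repeatedly, with seeds at the first step only, and set
\[
g_{j+1}=g_j+\Delta_j,\quad \lambda_{j+1}=\lambda_j^{1+2\epsilon_j},\quad a_{j+1}=a_j-3d_j,\quad b_{j+1}=b_j-2d_j.
\]
We put $\kappa_{j+1}=\kappa_j+\frac1{10}$ if $\lambda_{j+1}\ge\lambda_*(\kappa_j+\frac1{10})$, and $\kappa_{j+1}=\kappa_j$ otherwise. Both choices are allowed by \eqref{gain}. As long as $\kappa_j$ stays fixed, $\log\log\lambda_j$ increases by $\log(1+2\epsilon_j)$ at each step. Hence $\lambda_j\to\infty$ and $\kappa_j\to\infty$, and
\[
\sum_{j:\,\kappa_j=\kappa}d_j\le\frac{C\kappa}{\log\log\max(\lambda_0,\lambda_*(\kappa))},
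\]
with $C$ absolute. We enlarge the thresholds so that $\log\log\lambda_*(\kappa)\ge\kappa^3$. Then $\sum_jd_j\to0$ as $\lambda_0\to\infty$. For large $\lambda_0$ we thus have $a_j>a$, $b_j>\delta$ and $\sum_j\lambda_j^{-1}\le\gamma_0$. By \eqref{incr},
\[
\|g_j-g_0\|_{C^n}\le A_n\sum_{i=1}^j\lambda_i^{n-n_0-1}\le\gamma_0A_n\lambda_j^{(n-n_0)_+}.
\]
So every $g_j$ is $(\lambda_j,\kappa_j,a_j,b_j)$-approximate, and the induction continues.

Since $\kappa_j\to\infty$, \eqref{incr} shows that $g_j$ converges in $C^\infty$ to a metric $g$. It satisfies $\Ric(g)=0$ in $\Omega_\delta$, and $g-g_0$ is supported in $\mc U_0\cap\{x\ge a\}$. If $\kappa_0\ge4(n+1)$, then $\|g-g_0\|_{C^n}\le A_n\sum_j\lambda_j^{-1}$, which is as small as we wish. This proves Theorem \ref{thm3}(1).

\subsection{Absence of Killing fields}

Let $w$, $\nu$, $\epsilon$ belong to the first step, and put $\mu=\lambda_0^{-\kappa_0/2}\nu^2$. We let $\lambda_0\to\infty$. Since $\sum_j\lambda_j^{-\epsilon}\le\sum_jd_j\le1$, \eqref{incr} gives
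\[
\sum_{j\ge1}\|\Delta_j\|_{C^3}\le\lambda_0^{(1+2\epsilon)(-\kappa_0/2+2+4\epsilon)}=o(\mu).
\]
Therefore
\begin{equation}\label{dom}
\|g-g_0-w\|_{C^3}=o(\mu),\qquad \|g-g_0\|_{C^2}=o(\mu).
\end{equation}

Suppose that a Killing field $Z$ of $(\mc V,g)$ agrees near $z_*$ with some $Z_0\in\mathfrak k$, normalized in a fixed norm. Along any curve, the $1$-jet of a Killing field solves a linear differential equation whose coefficients involve at most two derivatives of the metric. Join $z_*$ to small balls about the $z_i$ by fixed curves in $\mc V$. By \eqref{dom}, $Z-Z_0=o(\mu)$ in $C^1$ on these balls. Since $\mc L_Z\Rm(g)=0$ and $\mc L_{Z_0}\Rm(g_0)=0$, it follows that
\[
Z_0^\sigma\partial_\sigma\big(\Rm(g)-\Rm(g_0)\big)=o(\mu)
\]
there. By \eqref{dom}, this reads
\[
\sum_\alpha\sqrt{c_\alpha}\,\nu_\alpha^2\,Z_0(u_\alpha)\sin(\nu_\alpha u_\alpha)\,\mc B_\alpha=o(\mu).
\]
Here $\mc B_\alpha$ is the Kulkarni--Nomizu product of $\ud u_\alpha\otimes\ud u_\alpha$ with the leading amplitude of $w_\alpha$. It is non-zero wherever $T_\alpha$ is.

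Take the coordinate inner product with $\chi_iZ_0(u_i)\sin(\nu_iu_i)\mc B_i$, where $i$ is a seed and $\chi_i\ge0$ is a fixed bump function at $z_i$, and integrate. By \eqref{cross}, the terms with $\alpha\ne i$ and the second harmonic are $o(\mu)$. Since $c_i=\lambda_0^{-\kappa_0}$ and $\nu_i\ge\nu$, what remains is
\[
\int\chi_i\,Z_0(u_i)^2|\mc B_i|^2=o(1).
\]
These integrals do not depend on $\lambda_0$. As $Z_0(u_i)=g_0(Z_0,v_i)$ at $z_i$, their sum is bounded below on the unit sphere of $\mathfrak k$, by \eqref{seed}. This is a contradiction for large $\lambda_0$, and the proof of Theorem \ref{thm3} is complete. \qed

\end{document}
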